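# Approximation in energy of planar Sobolev homeomorphisms, and absence of a Lavrentiev gap in planar elasticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a planar $W^{1,p}$ homeomorphism, $p>1$, of finite elastic energy $\int |Du|^p+h(\det Du)$ is a limit of diffeomorphisms in norm and in energy. We also prove that a $W^{1,p}$ homeomorphism with $W^{1,q}$ inverse can be approximated together with its inverse, for all $1\le p,q<\infty$. The first result extends to non-injective deformations. It shows that the planar displacement problem of neo-Hookean type has no Lavrentiev gap. For $p<2$, the energy statements require a volume condition, which is also necessary.

## 1. Introduction

Stored energies in nonlinear elasticity blow up as the determinant tends to zero. Ball [4] raised the question whether such energies have minimizing sequences of smooth or piecewise affine invertible maps. Approximation in the Sobolev norm, the Ball–Evans problem, was proposed as the first step. The following is known.

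* **Approximation in norm.** Planar $W^{1,p}$ homeomorphisms are limits of diffeomorphisms, by Iwaniec–Kovalev–Onninen [15] for $p>1$ and Hencl–Pratelli [14] for $p=1$. The three-dimensional statement is the subject of the recent preprints [20].
* **The closure in norm.** Monotone Sobolev maps are limits of homeomorphisms (Iwaniec–Onninen [16]). The closure of the diffeomorphisms consists of the non-crossing maps (De Philippis–Pratelli [9]). If $\det Du>0$ a.e., it suffices to test non-crossing on single curves (Campbell–Pratelli–Radici [7]).
* **Approximation with the inverse.** This is known for bi-Lipschitz maps (Daneri–Pratelli [8]) and in $W^{1,1}$ (Pratelli [21]).

Convergence in norm gives no control of an energy that is singular at $\det Du=0$. Hencl's survey [12, Open problem 4] asks for planar approximation in the two model energies
$$E_1(u)=\int |Du|^p+(\det Du)^{-a},\qquad E_2(u)=\int|Du|^2+\int|Du^{-1}|^2 .$$
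The second question, for general exponents, is [15, Question 4.2]. We answer both on bounded domains, the first for $p>1$.

Throughout, $\Omega,\Omega'\subset\mathbb R^2$ are bounded domains, homeomorphisms are onto and preserve orientation, and $J_u=\det Du$. "Piecewise affine" refers to a locally finite triangulation.

Call $h:(0,\infty)\to[1,\infty)$ *admissible* if it is convex and $h(\lambda t)\le C h(t)$ for $\frac12\le\lambda\le2$. Examples are $1+t^{-a}$ with $a>0$, and $1+t^2-\log t$. We seek the convergence
$$u_k\to u\ \text{ in }W^{1,p}(\Omega),\qquad h(J_{u_k})\to h(J_u)\ \text{ in }L^1(\Omega).\tag{1.1}$$
An admissible $h$ is either nonincreasing or satisfies $h(t)\ge ct$. So (1.1), for diffeomorphisms $u_k:\Omega\to\Omega'$, forces the condition
$$h\text{ is nonincreasing,}\quad\text{or}\quad\int_\Omega J_u=|\Omega'|.\tag{V}$$
For homeomorphisms with $p\ge2$, (V) is automatic.

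**Theorem A.** *Let $1<p<\infty$ and let $h$ be admissible. Let $u:\Omega\to\Omega'$ be a $W^{1,p}$ homeomorphism with $J_u>0$ a.e., $h(J_u)\in L^1$, and (V). Then there are $C^\infty$ diffeomorphisms $u_k:\Omega\to\Omega'$ that satisfy (1.1), converge uniformly to $u$, and have $u_k-u\in W_0^{1,p}$.*

**Theorem B.** *Let $1\le p,q<\infty$, and let $u:\Omega\to\Omega'$ be a $W^{1,p}$ homeomorphism with $u^{-1}\in W^{1,q}$. Then there are $C^\infty$ diffeomorphisms $u_k:\Omega\to\Omega'$ with $u_k\to u$ in $W^{1,p}(\Omega)$ and $u_k^{-1}\to u^{-1}$ in $W^{1,q}(\Omega')$.*

In both theorems the $u_k$ can instead be piecewise affine homeomorphisms. Energy minimizers are not known to be homeomorphisms in general, so the next result does not assume injectivity.

**Theorem C.** *Let $\Omega$ be the image of the unit disc $\mathbb D$ under a bi-Lipschitz homeomorphism of $\mathbb R^2$. Let $u_0$ be a bi-Lipschitz homeomorphism of $\mathbb R^2$, and put $\Omega'=u_0(\Omega)$. Let $1<p<\infty$, let $h$ be admissible, and let $u\in u_0+W^{1,p}_0(\Omega;\mathbb R^2)$ satisfy $J_u>0$ a.e. and $h(J_u)\in L^1$. Call $u$ approximable if (1.1) holds for some bi-Lipschitz $C^\infty$ diffeomorphisms $u_k:\Omega\to\Omega'$ equal to $u_0$ on $\partial\Omega$.*

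1. *If $p\ge2$, then $u$ is approximable.*
2. *If $p<2$, then $u$ is approximable if and only if (V) holds and $u$ is a $W^{1,p}$ limit of homeomorphisms $\overline\Omega\to\overline{\Omega'}$ equal to $u_0$ on $\partial\Omega$.*

*If $\Omega$ is a polygon and $u_0$ is piecewise affine on $\partial\Omega$, the $u_k$ can instead be homeomorphisms with finitely many affine pieces.*

On the square with identity boundary values, the last condition in part 2 is equivalent to the "non-crossing on lines" property of [7]. Together with (V), that property therefore characterizes the closure of the diffeomorphisms in energy.

**Corollary D (no Lavrentiev gap).** *Let $\Omega,u_0,h$ be as in Theorem C and let $p\ge2$. Let $W(F)=+\infty$ for $\det F\le0$, and let $W$ be continuous on $\{\det F>0\}$ with*
$$c\big(|F|^p+h(\det F)\big)-C\le W(F)\le C\big(|F|^p+h(\det F)\big).$$
*Then $\int_\Omega W(Du)$ has the same infimum over $u_0+W_0^{1,p}$ as over bi-Lipschitz diffeomorphisms with boundary values $u_0$.*

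This follows from (1.1) and Vitali's theorem. It covers, for example, the compressible neo-Hookean energy, in the class where Ball [3] finds minimizers. Gaps do occur in the plane under other boundary conditions [2, 10], and in dimension three [5]. We do not treat $p=1$ in Theorem A, or the exact constraint $J_u=1$.

**Method.** We divide the target into small cells. We triangulate the domain at a variable scale, chosen so that stretching one triangle across a whole cell costs no more than the maximal function of $Du$. We then keep only the combinatorics of $u$ and redraw it in each cell, using the freedom gained to control either the inverse or the Jacobian. This gives equi-integrable energies. A surgery at Lebesgue points then gives convergence.

Pulling back a target grid is used in [15], and Lebesgue squares in [8, 14]. Section 4 adapts Kovalev's extension method [17]. The layout in Section 5 is inspired by cartograms of Hamiltonian planar graphs [1].

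## 2. Preliminaries

We write $|F|$ for the operator norm, $\operatorname{avg}_E$ for the mean over $E$, and $d,d'$ for the distances to $\partial\Omega,\partial\Omega'$. In Sections 2–5, the constants in $\lesssim$ and $\approx$ are absolute or depend only on those in the hypotheses. We use the following known results.

**(Q1)** [22] An $L$-bi-Lipschitz embedding of the boundary of a square into $\mathbb R^2$ extends to a $C(L)$-bi-Lipschitz embedding of the square.

**(Q2)** [8, Theorems 1.1, 1.2] Let $g$ be an $L$-bi-Lipschitz homeomorphism on a bounded open set $U$, and let $s<\infty$. There are $C(L)$-bi-Lipschitz homeomorphisms $g_k:U\to g(U)$, equal to $g$ on $\partial U$, with $g_k^{\pm1}\to g^{\pm1}$ uniformly and in $W^{1,s}$. They can be chosen smooth or piecewise affine. If $U$ is polygonal and $g$ is piecewise affine on $\partial U$, finitely many pieces suffice, with constant $C(L,U)$. Since the constants do not depend on $k$, also $h(J_{g_k})\to h(J_g)$ in $L^1$.

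**(Q3)** [13, 21] A planar $W^{1,1}$ homeomorphism $f$ is differentiable a.e., $J_f\ge0$, and $\int_EJ_f\le|f(E)|$. Equality holds if $f$ is differentiable on $E$, or if $f\in W^{1,2}$. If also $f^{-1}\in W^{1,1}$, then $Df=0$ a.e. on $\{J_f=0\}$.

**(Q4)** (Beurling's estimate [11]) Let $X$ be a Jordan domain, $x\in X$, $\xi\in\partial X$ and $r<R$. If $|x-\xi|\le r$, then $\partial X\setminus B(\xi,R)$ has harmonic measure $\lesssim\sqrt{r/R}$ at $x$. If $|x-\xi|\ge R$, the same bound holds for $\partial X\cap\overline B(\xi,r)$.

**(Q5)** [16] Let $1<p<\infty$. A continuous $W^{1,p}$ map of $\overline{\mathbb D}$ onto itself with connected fibres, equal to the identity on $\partial\mathbb D$, is a $W^{1,p}$ limit of homeomorphisms with the same boundary values.

If $f$ is a $W^{1,1}$ homeomorphism, then $\operatorname{diam}f(B(x,r))$ is at most the length of $f(\partial B(x,s))$ for $r<s<2r$. Integrating in $s$ gives
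$$\operatorname{diam}f(B(x,r))\le\frac1r\int_{B(x,2r)}|Df|.\tag{2.1}$$

**Meshes.** Let $r$ be a positive 1-Lipschitz function on a bounded domain $U$, with $r\le\operatorname{dist}(\cdot,\partial U)$. Take the maximal dyadic squares $Q\subset U$ with $\operatorname{diam}Q\le10^{-3}\min_Qr$. Touching squares have side ratio at most 2. Join the centre of each square to all vertices of squares lying on its boundary.

The result, the *mesh of $r$*, is a locally finite triangulation of $U$ by right isosceles triangles. A triangle $T$ has diameter $\ell_T$ with $10^{-4}r\le\ell_T\le10^{-3}r$ on $T$. Up to similarity, there are only finitely many connected patterns of any given number of triangles. In particular, disjoint edges near $T$ are at distance $\gtrsim\ell_T$. A *mesh disc* is a closed Jordan polygon that is a union of at least two mesh triangles.

## 3. An adapted tiling

In Sections 3–5, $f:\Omega\to\Omega'$ is a $W^{1,1}$ homeomorphism and $0<\tau<\frac12$. We fix a positive $\frac14$-Lipschitz function $\sigma$ on $\Omega'$ with
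$$\sigma\le\tau^2d',\qquad\sigma\circ f\le\tau^2d .$$

In the mesh of $\sigma$, join the barycentre of each triangle to the midpoints of its sides. This gives a graph $G$ whose vertices, the barycentres, have degree three. Its closed faces $S$ are called *cells*. A cell has at most eight edges, and there are finitely many shapes of cells. Put $\sigma_S=\min_S\sigma$. Each cell is uniformly bi-Lipschitz to a disc of radius $\sigma_S$.

Fix sufficiently small absolute constants $\varepsilon_0\ll\eta\ll1$. Define
$$\rho(x)=\sup\Big\{r\le\tau d(x):\ \operatorname{diam}f(B(x,r))\le\varepsilon_0\inf_{B(x,r)}\sigma\circ f\Big\}.$$
If $r$ is allowed at $x$ and $|x-x'|<r$, then $r-|x-x'|$ is allowed at $x'$. So $\rho$ is positive and 1-Lipschitz. Either $\rho(x)=\tau d(x)$, or by continuity $\operatorname{diam}f(B(x,\rho(x)))\ge\frac12\varepsilon_0\sigma(f(x))$. By (2.1), in both cases
$$\frac{\sigma(f(x))}{\rho(x)}\lesssim\tau+\operatorname{avg}_{B(x,2\rho(x))}|Df|.\tag{3.1}$$
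Let $\mathcal T$ be the mesh of $\rho$. Its triangles satisfy $\operatorname{diam}f(T)\le\varepsilon_0\min_T\sigma\circ f$.

**Lemma 3.1.** *There is an embedding $\iota$ of $G$ into the 1-skeleton of $\mathcal T$ with the following properties.*

1. *The mesh discs $X_S$ bounded by $\iota(\partial S)$ form a locally finite cover of $\Omega$, and $X_S\cap X_{S'}=\iota(S\cap S')$ for $S\ne S'$. The map $\iota$ preserves the orientation of each $\partial S$.*
2. *$\operatorname{diam}(S\cup f(X_S))\le\sigma_S/100$ and $\frac12|S|\le|f(X_S)|\le2|S|$.*
3. *If $f^{-1}\in W^{1,1}$, then $\mathcal H^1(\partial X_S)\lesssim\sigma_S\operatorname{avg}_{B(y,\sigma(y))}|Df^{-1}|$ for all $y\in S$.*

*Proof.* For each vertex $v$ of $G$, choose a circle $c_v$ about $v$ with radius in $[\eta\sigma(v),2\eta\sigma(v)]$. For each edge $e$, choose a translate $c_e$ of $e$ by a vector of length at most $\varepsilon_0\min_e\sigma$. If $f^{-1}\in W^{1,1}$, Fubini's theorem lets us choose each of these curves $c$ so that $\mathcal H^1(f^{-1}(c))$ obeys the bound in 3 for every adjacent cell.

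Let $H(c)$ be the union of the boundaries of the triangles meeting $f^{-1}(c)$. It is a finite connected graph, and its image lies within $\varepsilon_0\sigma$ of $c$. The graphs $H(c_v)$ are pairwise disjoint. If $e$ joins $v$ to $w$, then $H(c_e)$ meets $H(c_v)$ and $H(c_w)$, and no other $H(c_{v'})$.

Let $\gamma_e$ be a shortest edge path in $H(c_e)$ from $H(c_v)$ to $H(c_w)$. It meets these two graphs only at its endpoints. A mesh edge that meets $f^{-1}(c_v)$ belongs to $H(c_v)$, so $f(\gamma_e)$ stays outside both circles. Since $\varepsilon_0\ll\eta$, the paths $\gamma_e$ are pairwise disjoint.

In each $H(c_v)$, take a minimal tree containing the endpoints of the three incident paths. Together with those paths it has exactly one branch point, of degree three. Call it $\iota(v)$. The trees and paths form a subdivision of $G$, which defines $\iota$.

The Jordan curve $f\iota(\partial S)$ lies in the $3\eta\sigma_S$-neighbourhood of $\partial S$ and is homotopic to $\partial S$ there. Its closed interior $\widetilde S$ thus differs from $S$ only in that neighbourhood. With $X_S=f^{-1}(\widetilde S)$, this gives 2 and the statement on orientation.

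By the Schoenflies theorem, extend $f\circ\iota$ to a homeomorphism $S\to\widetilde S$ for each $S$. The resulting self-map of $\Omega'$ moves $y$ by at most $d'(y)/4$. It is therefore properly homotopic to the identity and has degree one. Hence each point outside the nowhere dense set $f\iota(G)$ lies in exactly one $\widetilde S$. The locally finite family $\{\widetilde S\}$ thus covers $\Omega'$ with disjoint interiors, and 1 follows.

Finally, let $x\in T\cap f^{-1}(c)$. The connected set $f^{-1}(c)$ is not contained in $B(x,\rho(x))$, because $\operatorname{diam}c>\varepsilon_0\sigma(f(x))$. So it has length at least $\ell_T$ in $B(x,\ell_T)$. These balls, one for each $T$, have bounded overlap. Hence $\mathcal H^1(H(c))\lesssim\mathcal H^1(f^{-1}(c))$, which gives 3. ∎

We call the $X_S$ *tiles*. A *filling* is a locally bi-Lipschitz homeomorphism $g:\Omega\to\Omega'$ with
$$g(X_S)=S\ \text{ for all }S,\qquad|Dg|\lesssim\frac{\sigma\circ f}{\rho}\ \text{ a.e.}\tag{3.2}$$
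Every filling satisfies $|g-f|\le\sigma\circ f$. We construct two fillings.

## 4. A filling that controls the inverse

**Lemma 4.1.** *Let $X$ be a mesh disc and $\psi:\partial X\to\partial\mathbb D$ a bi-Lipschitz homeomorphism. Suppose that its speed satisfies $1/\Lambda\le|\psi'|\lesssim1/\ell_T$ on each boundary edge, where $T\subset X$ is the triangle containing that edge. Then $\psi$ extends to a bi-Lipschitz homeomorphism $\Psi:X\to\overline{\mathbb D}$ with $|D\Psi|\lesssim1/\ell_T$ on each $T$ and $|D\Psi^{-1}|\lesssim\Lambda$.*

*Proof.* Let $\varphi:\overline{\mathbb D}\to X$ be a Riemann map sending the cube roots of unity to three mesh vertices. Write $\psi(\varphi(e^{is}))=e^{ik(s)}$, with $k$ increasing and $k(s+2\pi)=k(s)+2\pi$. For $t>0$ put
$$\alpha=\frac1t\int_s^{s+t}k,\qquad\beta=\frac1t\int_{s-t}^sk,\qquad\Theta(s+it)=\frac{\alpha+\beta}2+i(\alpha-\beta).$$
This is the Beurling–Ahlfors extension [6]. It is a homeomorphism of the closed upper half-plane that extends $k$ and is $C^1$ in the interior. Differentiation gives
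$$\frac{k(s+t)-k(s+t/2)}{2t}\le\alpha_t\le\alpha_s=\frac{k(s+t)-k(s)}t,$$
and the symmetric bounds for $-\beta_t$ and $\beta_s$. Also $J_\Theta=\alpha_t\beta_s+\alpha_s|\beta_t|$. So the singular values $\lambda_-\le\lambda_+$ of $D\Theta$ satisfy
$$t\lambda_+\lesssim k(s+t)-k(s-t),$$
$$t\lambda_-\gtrsim\min\{k(s+t)-k(s+t/2),\ k(s-t/2)-k(s-t)\}.$$

We have $\Theta(w+2\pi)=\Theta(w)+2\pi$ and $|\operatorname{Im}\Theta-t|\le2\pi$. Hence $\widehat\Theta(e^{iw})=e^{i\Theta(w)}$, $\widehat\Theta(0)=0$, defines a homeomorphism of $\overline{\mathbb D}$ with singular values $\approx\lambda_\pm$. Set $\Psi=\widehat\Theta\circ\varphi^{-1}$.

Fix $z=e^{is-t}$, with $x=\varphi(z)\in T$. Put $r=\operatorname{dist}(x,\partial X)$, $\bar t=\min(t,1)$ and $I_z=\exp(i[s-t,s+t])$. Koebe's theorem gives $|\varphi'(z)|\approx r/\bar t$. The Poisson kernel shows:

(∗) *Every arc of length at least $\bar t/2$ that meets $I_z$ has harmonic measure at least $c_1$ at $z$, where $c_1>0$ is absolute.*

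By (Q4), $\varphi$ maps such an arc to a set of diameter $\gtrsim r$. So $k$ increases by $\gtrsim r/\Lambda$ along it. An interval of length $t/2$ contains $\lfloor t/\bar t\rfloor$ non-overlapping intervals of length $\bar t/2$. Hence $\lambda_-\gtrsim r/(\Lambda\bar t)$, that is, $|(D\Psi(x))^{-1}|\lesssim\Lambda$.

Periodicity gives $\lambda_+\lesssim1/\bar t$, so $|D\Psi(x)|\lesssim1/r$. This is the required bound unless $r<c\ell_T$, where $c$ is a small absolute constant.

In that case let $\xi\in\partial X$ be nearest to $x$. By (Q4) there is an absolute $M$ such that $\partial X\setminus B(\xi,Mr)$ has harmonic measure less than $c_1$ at $x$. For small $c$, the ball $B(\xi,Mr)$ meets at most two boundary edges, which are then adjacent and make an angle of at least $\pi/4$. So $\partial X\cap B(\xi,Mr)$ lies in a boundary arc $N$ of length $\lesssim r$ containing at most one vertex.

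The arc complementary to $\varphi^{-1}(N)$ contains two cube roots of unity and has harmonic measure less than $c_1$. By (∗), it misses $I_z$. Thus $t<\pi$, $\varphi(I_z)\subset N$, and $k(s+t)-k(s-t)\lesssim r/\ell_T$. This gives $|D\Psi(x)|\lesssim1/\ell_T$.

Both $\Psi$ and $\Psi^{-1}$ are continuous, and $C^1$ in the interior away from one point. The bounds therefore make them Lipschitz. ∎

**Proposition 4.2.** *If $f^{-1}\in W^{1,1}$, there is a filling $g$ with*
$$|Dg^{-1}(y)|\lesssim\operatorname{avg}_{B(y,\sigma(y))}|Df^{-1}|\quad\text{for a.e. }y.$$

*Proof.* Map each path $\iota(e)$ onto $e$ at constant speed. On a boundary edge of $X_S$ contained in $T$, this speed lies between $c\sigma_S/\mathcal H^1(\partial X_S)$ and $C\sigma_S/\ell_T$. Identify $S$ with a disc of radius $\sigma_S$ by a uniformly bi-Lipschitz map, and apply Lemma 4.1 with $\Lambda\approx\mathcal H^1(\partial X_S)$. By Lemma 3.1, the extensions fit together and satisfy the stated bound. ∎

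## 5. A filling that controls the Jacobian

A *marked polygon* is a closed Jordan polygon with finitely many marked boundary points, including all corners. Its *sides* are the segments between consecutive marked points.

Let $\Pi_m$ be the regular $m$-gon inscribed in the unit circle. An *$a$-chart* of a marked polygon $P$ with $m$ sides is a bi-Lipschitz homeomorphism $\phi:\Pi_m\to P$ that maps sides affinely to sides and satisfies
$$|D\phi|\lesssim1,\qquad J_\phi\approx a .$$
The constants must not depend on $a$, which may be very small. The *width* of a triangle is its smallest altitude.

**Lemma 5.1.** *Suppose that $|P|\approx a$. Suppose that $P$ has a triangulation by boundedly many triangles of width $\gtrsim a$, whose boundary vertices are the marked points. Then $P$ has an $a$-chart.*

*Proof.* Order the triangles, starting with one of largest area, so that each meets the union of its predecessors in exactly one or two edges. This is possible because a triangulated disc with more than one triangle has two free triangles [18, Chapter 3].

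For a triangle $\Delta$, put $s=|\Delta|/(10|P|)\le1/10$. The width assumption gives $\operatorname{diam}\Delta\lesssim|\Delta|/a\approx s$. In particular, the first triangle has an affine $a$-chart. We add the others one at a time.

Let $\Delta^*$ be an isosceles triangle with base of length $\approx1$ and height $s$. Any orientation-preserving affine bijection $\Delta^*\to\Delta$ has Jacobian $\approx|\Delta|/s\approx a$ and norm $\lesssim\operatorname{diam}\Delta/s\lesssim1$. Suppose that the union constructed so far has $m$ sides.

If $\Delta$ is attached along one edge, attach $\Delta^*$ outside the corresponding side of $\Pi_m$, and extend the chart affinely. Then identify $\Pi_m\cup\Delta^*$ with $\Pi_{m+1}$ by the map that is linear on the cone from $0$ over each side.

If $\Delta$ is attached along two edges, place $\Delta^*$ inside $\Pi_{m-1}$, based on a side. Identify the closure of $\Pi_{m-1}\setminus\Delta^*$ with $\Pi_m$ in the same way, so that the legs of $\Delta^*$ correspond to those two edges. Use the old chart there, and the affine map on $\Delta^*$.

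These identifications are bi-Lipschitz uniformly in $s\in(0,1/10]$, and the number of steps is bounded. ∎

A *comb* is a set
$$P=\big([0,t]\times[z_0,z_n]\big)\setminus\bigcup_{i\text{ odd},\ i<n}[0,t-w)\times(z_i,z_{i+1}),$$
where $n$ is odd, $z_0<\dots<z_n$ and $\frac12\le t-w<t\le1$. Its *tips* are the segments $\{0\}\times[z_i,z_{i+1}]$ with $i$ even.

**Lemma 5.2.** *Suppose that $n\lesssim1$, $z_n-z_0\lesssim1$, $w\approx a$, and $z_{i+1}-z_i\gtrsim a$ for all $i$. Mark the corners of $P$ and boundedly many points on the tips. If these divide the tips into segments of length $\approx a$, then $P$ has an $a$-chart.*

*Proof.* Clearly $|P|\approx a$. If $n=1$, then $P$ is a rectangle, which we triangulate by a fan from a right-hand corner. Otherwise put
$$R^-=(t,z_0),\quad R^+=Q_n=(t,z_n),$$
$$P_i=(t-w,z_i),\quad Q_i=(t-w+iw/n,\ z_i)\qquad(0<i<n).$$
Cut off the teeth along $R^-P_1$, along $P_{n-1}R^+$, and along $P_iP_{i+1}$ for even $i$ with $0<i<n-1$. Triangulate each tooth by a fan from a right-hand corner. The remainder consists of:

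* the triangles $R^-P_1Q_1$ and $R^+P_{n-1}Q_{n-1}$;
* the trapezoids $P_iQ_iQ_{i+1}P_{i+1}$, $1\le i\le n-2$, each of which we cut by a diagonal;
* the triangles $R^-Q_iQ_{i+1}$, $1\le i\le n-1$.

Every triangle of the remainder has a horizontal section of length at least $w/n$. Hence each triangle, in the teeth or in the remainder, has area comparable to that of its axis-parallel bounding box. Both sides of that box are $\gtrsim a$. So all widths are $\gtrsim a$, and Lemma 5.1 applies. ∎

The next lemma is the main construction. Its constants do not depend on the number of triangles.

**Lemma 5.3.** *Let $X$ be a mesh disc. Give its triangles weights $a_T>0$, with $\sum a_T\approx1$ and $a_T\approx a_{T'}$ for touching triangles. Declare between one and eight boundary edges to be long. For a boundary edge $E\subset T$, put $b_E=1$ if $E$ is long and $b_E=a_T$ otherwise.*

*Then there is a bi-Lipschitz homeomorphism $\Psi:X\to[-1,1]\times[0,H]$, with $H\approx1$, such that*
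$$|D\Psi|\lesssim\frac1{\ell_T},\qquad J_\Psi\approx\frac{a_T}{\ell_T^2}\quad\text{on }T,$$
*and $\Psi$ has speed $\approx b_E/\ell_T$ along each boundary edge $E\subset T$.*

*Proof.* We cut $X$ into faces along one long arc and a system of chords, and draw each face as a comb.

*Step 1: the arc.* List the boundary edges cyclically as $E_0,\dots,E_N,E_{N+1}=E_0$, with $E_0$ long. Let $V_i=E_{i-1}\cap E_i$.

Take a simple arc $\Gamma$ that starts and ends at two interior points of $E_0$ and runs once around $X$, close to $\partial X$, passing $V_1,\dots,V_{N+1}$ in turn. It crosses an interior edge once near each endpoint that this edge has on $\partial X$. It divides $X$ into two discs: a thin collar, called the *outer part*, and the *inner part*. Cut the collar by short disjoint arcs, called *posts*, from each $V_i$ to a point $Y_i\in\Gamma$. Apart from $V_i$, each post lies in the interior of one triangle.

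We enlarge the outer part by *fingers*. To add a finger, take a tree in the inner part that meets the boundary of that part only at one leaf on $\Gamma$, its root. Transfer a thin regular neighbourhood of the tree to the outer part, and reroute $\Gamma$ around it.

The first finger is rooted before $Y_1$. Its tree is a spanning tree of the dual graph of the triangulation, with added branches to the root and to every interior vertex of $X$. This tree enters every triangle and crosses each edge at most once.

Then add one finger rooted between $Y_i$ and $Y_{i+1}$ for each long $E_i$ with $1\le i\le N$, and one rooted after $Y_{N+1}$. The tree of each is a path that runs backwards, parallel to the current $\Gamma$, until it has followed the whole contour of the first finger.

Every finger thus enters every triangle. There are at most nine fingers, and each one after the first at most triples the number of crossings of $\Gamma$ with any edge. So the final $\Gamma$ crosses each edge boundedly many times. All mesh vertices now belong to the outer part.

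*Step 2: the faces.* The *inner chords* are the components of the intersections of interior mesh edges with the inner part. Wherever the tree of a finger crosses an edge, the short piece of that edge across the finger is an *outer chord*. Chords have both ends on $\Gamma$, and chords on the same side of $\Gamma$ are disjoint.

The arc $\Gamma$, the posts and the chords cut $X$ into discs, called *faces*. An inner face lies in one triangle. An outer face lies near one triangle or one boundary edge. So each face meets boundedly many triangles, and conversely. For a face $F$, let $a_F$ and $\ell_F$ be the weight and diameter of some triangle meeting it. Then $\sum_Fa_F\approx1$.

Mark the ends of $\Gamma$, the points $Y_i$, and the crossings of $\Gamma$ with edges. They divide $\Gamma$ into *gaps*, each contained in one triangle.

*Step 3: the drawing.* Draw $\Gamma$ as $\{0\}\times[0,H]$, giving each gap in $T$ the length $a_T$. Then $H\approx1$. Let $y_i$ be the height of $Y_i$, and put $y_0=0$ and $y_{N+2}=H$. Then
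$$y_{i+1}-y_i\approx b_{E_i}\qquad(0\le i\le N+1).\tag{5.1}$$
Indeed, if $E_i$ is long, this part of $\Gamma$ goes around a finger and so has a gap in every triangle. Otherwise it consists of boundedly many gaps near $E_i$.

The posts cut the outer part into discs, which we assign to the rectangles $[-1,0]\times[y_i,y_{i+1}]$. We assign the inner part to $[0,1]\times[0,H]$. Each of these discs is bounded by an arc of $\Gamma$ and a complementary arc, its *rim*. We regard the rim as one more chord.

Within each disc, the intervals of $\Gamma$ spanned by the chords are nested or disjoint. So each face $F$ has one outermost chord, its *parent*. Its other chords are its *children*. Put
$$w_F=\frac{a_F}{2\sum_{F'}a_{F'}}\approx a_F .$$
Give rims depth $1$. If the parent of $F$ has depth $t$, give its children depth $t-w_F$. Always $t-w_F\ge\frac12$. Draw a chord of depth $t$, with ends at heights $y<y'$, as the polygonal path
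$$(0,y),\ (\pm t,y),\ (\pm t,y'),\ (0,y'),$$
with the plus sign in the inner part and the minus sign in the outer part.

These paths cut $[-1,1]\times[0,H]$ into combs and reflected combs, one for each face, with the same incidences as the faces. The comb of $F$ satisfies Lemma 5.2 with $a=a_F$. Its tips consist of boundedly many gaps on $\partial F$, and the interval spanned by a child contains a gap that touches $F$.

*Step 4: the map.* Mark two more points on each chord in $X$, corresponding to its two bends. On rims, choose them so that each post corresponds to $[-1,0]\times\{y_i\}$.

In each triangle, the configuration consists of boundedly many arcs and marked points, so it has one of finitely many topological types. We may therefore redraw it, without changing the incidences, so that the marked points on each edge are equally spaced and the configuration in each triangle is an affine copy of one of finitely many polygonal models.

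Each face with its marked points is then similar to one of finitely many polygons. Hence there is a bi-Lipschitz map $F\to\Pi_m$, with singular values $\approx1/\ell_F$, that sends each arc between consecutive marked points onto a side at constant speed. Compose it with the chart of the comb of $F$, matching marked points. We reflect the whole drawing if needed to preserve orientation.

These maps agree on common arcs, since they have constant speed there. They define $\Psi$ and give the interior estimates. The boundary estimate on $E_1,\dots,E_N$ is (5.1). The edge $E_0$ is divided into seven equal pieces, each mapped onto a segment of length $\approx1$. ∎

We now choose the weights. Let $N_0$ be an absolute bound for the number of triangles of $\mathcal T$ touching a given one, and for the ratio of their areas. Let it also bound the same quantities for cells. Write $\nu$ for the distance in the graph of touching triangles, or of touching cells. With $\theta=1/(2N_0^3)$, define
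$$\mathcal A\phi=\frac{\sum_{T'}\theta^{\nu(T,T')}\int_{T'}\phi}{\sum_{T'}\theta^{\nu(T,T')}|T'|}\quad\text{on }T .$$
The denominator lies in $[|T|,2|T|]$. Thus $\mathcal A$ is a positive operator with $\mathcal A1=1$, and for $\phi\ge0$,
$$\int_\Omega\mathcal A\phi\le2\int_\Omega\phi,\qquad\mathcal A\phi\ge\tfrac12\operatorname{avg}_T\phi\ \text{ on }T.\tag{5.2}$$

**Proposition 5.4.** *Let $\omega\ge0$ satisfy $\frac14|S|\le\int_{X_S}\omega\le4|S|$ for every cell $S$. Then there is a filling $g$ with $J_g\approx\mathcal A\omega$ a.e.*

*Proof.* Put $m_T=\sum_{T'}\theta^{\nu(T,T')}\int_{T'}\omega$. Then $m_T\ge\theta m_{T'}$ for touching triangles. If $T\subset X_S$ and $T'\subset X_{S'}$, then $\nu(T,T')\ge\nu(S,S')$. Hence
$$\tfrac14|S|\le\sum_{T\subset X_S}m_T\le2\sum_{S'}(N_0\theta)^{\nu(S,S')}\int_{X_{S'}}\omega\le8|S|\sum_{k\ge0}(N_0^3\theta)^k=16|S|.$$
So the weights $a_T=m_T/|S|$ satisfy the hypotheses of Lemma 5.3 on $X_S$.

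Declare one mesh edge in each path $\iota(e)$ to be long. The values $b_E$ coming from the two adjacent tiles are comparable, and we fix either one. Then $\sum_{E\subset\iota(e)}b_E\approx1$. Define $g:\iota(e)\to e$ at constant speed on each $E$, with image lengths proportional to $b_E$.

Let $\Psi:X_S\to\mathcal R$ be the map onto a rectangle given by Lemma 5.3. The map $g\circ\Psi^{-1}:\partial\mathcal R\to\partial S$ has speed $\approx\sigma_S$. Identify $\mathcal R$ and $S$ with discs and extend this map radially. The extension has singular values $\approx\sigma_S$. Its composition with $\Psi$ defines $g$ on $X_S$. On $T$ we obtain $|Dg|\lesssim\sigma_S/\ell_T$ and $J_g\approx m_T/|T|\approx\mathcal A\omega$. ∎

## 6. Gluing and smoothing

**Lemma 6.1.** *For each $L\ge1$ there is $L'$ with the following property. Let $R\ge L'$. Let $g$ be a locally bi-Lipschitz embedding of $\{\,||z|-R|<10L\}$ with*
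$$|g(z)-z|\le L,\qquad|Dg|\le L,\qquad|(Dg)^{-1}|\le L .$$
*Then the restriction of $g$ to $\{|z|=R\}$ extends to an $L'$-bi-Lipschitz homeomorphism of $\mathbb R^2$ that is the identity where $||z|-R|\ge L'$.*

*Proof.* First, $g$ is $2L$-bi-Lipschitz on the circle. For $|z-z'|\ge4L$, use the displacement bound. Otherwise use the derivative bounds on $[z,z']$ and on $[g(z),g(z')]\subset B(z,5L)\subset g(B(z,7L))$.

Let $\gamma$ be the image of the circle, and put $b=100L$. On $\{|z|=R-b\}$ choose equally spaced points $z_k$, with consecutive distances in $[10b,20b]$. Let $g(w_k)$ be a point of $\gamma$ nearest to $z_k$. Then $|g(w_k)-z_k|\le b+L$ and $|w_k-z_k|\le b+2L$. For large $R$, the segments $[z_k,w_k]$ and $[z_k,g(w_k)]$ therefore make angles less than $\pi/4$ with the radial direction.

The segments $[z_k,w_k]$ cut the ring $R-b\le|z|\le R$ into quadrilaterals, uniformly bi-Lipschitz to a square of side $b$. The segments $[z_k,g(w_k)]$ cut the ring between $\{|z|=R-b\}$ and $\gamma$ into corresponding quadrilaterals. Map their boundaries by the identity on the inner circle, by $g$ on the outer circle, and affinely on the segments.

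This map is $C(L)$-bi-Lipschitz on the boundary of each quadrilateral. Opposite sides, and their images, are at distance $\approx b$. The angles at $z_k$ and $w_k$ are bounded below. At $g(w_k)$, for $\zeta\in[z_k,g(w_k)]$ and $y\in\gamma$, the choice of $w_k$ gives $|\zeta-y|\ge|\zeta-g(w_k)|$, and so
$$3|\zeta-y|\ge|\zeta-g(w_k)|+|y-g(w_k)|.$$
Extend over each quadrilateral by (Q1). Treat the ring $R\le|z|\le R+b$ in the same way. ∎

The same statement holds for the square $[-R,R]^2$, with a ring of width $CL$. To see this, conjugate by the radial bi-Lipschitz map that takes concentric squares to circles.

**Lemma 6.2.** *Let $g:\Omega\to\Omega'$ be a locally bi-Lipschitz homeomorphism, $1\le p,q<\infty$ and $\varepsilon>0$. There is a piecewise affine homeomorphism, and also a $C^\infty$ diffeomorphism, $v:\Omega\to\Omega'$ with $|v-g|\le\varepsilon d$ and*
$$\|Dv-Dg\|_p+\|Dv^{-1}-Dg^{-1}\|_q+\|h(J_v)-h(J_g)\|_1\le\varepsilon .$$

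*Proof.* Exhaust $\Omega$ by compact polygonal regions $P_n\subset\operatorname{int}P_{n+1}$. Apply (Q2) on disjoint thin neighbourhoods of the $\partial P_n$, making the map piecewise affine on each $\partial P_n$. Then apply the finite version of (Q2) on each component of $\Omega\setminus\bigcup\partial P_n$. With summable errors, this gives the piecewise affine map.

The smoothing is standard (compare [19]). We include it because we need local bounds. Near an open edge $(0,l)\times\{0\}$, the map is an affine map plus $\xi x_2^+$ for some vector $\xi$. Replace $x_2^+$ by $w\chi(x_2/w)$. Here $\chi$ is smooth and convex with $\chi(s)=s^+$ for $|s|\ge1$. Also $w=\kappa w_0(x_1)$, where $w_0>0$ is smooth and equals the distance to the endpoints near them. The new gradient is within $O(\kappa)$ of the segment joining the two old gradients. On that segment the determinant is affine, hence positive.

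After this is done for each edge, the map near a vertex has the form $re^{i\vartheta}\mapsto re^{\mu(\vartheta)+i\phi(\vartheta)}$ in translated coordinates, with $\phi'>0$ and $\phi-\vartheta$ periodic. Replace it by
$$r\exp\big(\lambda\mu+i(\lambda\phi+(1-\lambda)\vartheta)\big),$$
where $\lambda=\lambda(\log r)$ is a smooth cutoff increasing slowly from $0$ to $1$. In logarithmic coordinates the Jacobian is $1-\lambda+\lambda\phi'+O(\lambda')>0$. Translating $\lambda$ confines the change to an arbitrarily small disc, with the same derivative bounds.

Each change thus occurs on a set of arbitrarily small measure, with gradients in a fixed compact subset of $\{\det>0\}$. The result is a local diffeomorphism properly homotopic to $g$, hence a diffeomorphism. The errors can again be made summable. ∎

## 7. Proof of Theorems A and B

In Theorem B, the case $p=q=1$ is Pratelli's theorem [21]. Otherwise, after exchanging $u$ and $u^{-1}$ if necessary, we may assume $p>1$. We treat two settings together, the second for use in Section 8.

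* **(I)** $u$ is as in Theorem A or B, and $f_j=u$ for all $j$.
* **(II)** $\Omega=\Omega'=B(0,3)$. The $f_j$ are homeomorphisms equal to the identity outside $\mathbb D$, and $f_j\to u$ in $W^{1,p}$. Moreover $J_u>0$ a.e., $h(J_u)\in L^1$, and (V) holds.

We call Theorem B the *inverse case*, and the others the *Jacobian case*.

**Step 1: equi-integrable approximations.** The function
$$\sigma_0(y)=\min\Big\{1,\ d'(y),\ \inf_{j,x}\big(d(x)+|y-f_j(x)|\big)\Big\}$$
is positive and 1-Lipschitz on $\Omega'$. Let $\tau\to0$ along a sequence. Put $\delta=\tau^2$, $\sigma=\delta\sigma_0$ and $f=f_{j(\tau)}$, where $j(\tau)\to\infty$ so fast that $\|f-u\|_{W^{1,1}}\le\delta^4$.

In the inverse case, let $g=g_\tau$ be the filling of Proposition 4.2.

In the Jacobian case, $J_u\in L^1$ by (Q3) and Fatou's lemma, and $e_j=\int(J_u-J_{f_j})^+\to0$. For every Borel set $E$, (Q3) gives
$$\int_EJ_u\le|f_j(E)|+e_j .$$
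If $\int J_u=|\Omega'|$, passing to complements also gives $\int_EJ_u\ge|f_j(E)|-e_j$.

In setting (I), $e_j=0$. In setting (II), there is no error on tiles missing $\overline{\mathbb D}$, and for fixed $\tau$ the remaining cells lie in a finite family independent of $j$. So, increasing $j(\tau)$, we have $\int_{X_S}J_u\le3|S|$ for all $S$. If $\int J_u=|\Omega'|$, we also have $\int_{X_S}J_u\ge|S|/4$ for all $S$.

Put $\omega=J_u+|S|/|X_S|$ on tiles where this lower bound fails, and $\omega=J_u$ elsewhere. By (V), $h(\omega)\le h(J_u)$. Let $g=g_\tau$ be the filling of Proposition 5.4. Admissibility and Jensen's inequality give
$$h(J_g)\le Ch(\mathcal A\omega)\le C\mathcal A\big(h(J_u)\big).$$
In the inverse case we have instead
$$|Dg^{-1}(y)|^q\le C\operatorname{avg}_{B(y,\sigma(y))}|Du^{-1}|^q .$$

Both averaging operators are bounded on $L^1$ and on $L^\infty$, uniformly in $\tau$. For the second, use Fubini's theorem and the fact that $\sigma$ is $\frac14$-Lipschitz. Split the fixed integrand into a bounded part and a part that is small in $L^1$. It follows that $\{h(J_{g_\tau})\}$, respectively $\{|Dg_\tau^{-1}|^q\}$, is equi-integrable.

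In both cases, (3.1) and (3.2) give $|Dg|\lesssim\tau+M(1_\Omega|Df|)$, where $M$ is the maximal operator. Since $p>1$, the right side converges in $L^p$. So $\{|Dg_\tau|^p\}$ is equi-integrable too.

**Step 2: behaviour near Lebesgue points.** In setting (I), let $Z$ be the set where $u$ is differentiable with $J_u>0$. In setting (II), let $Z=\mathbb D$. Write $A_x(z)=u(x)+Du(x)(z-x)$.

Almost every $x\in Z$ is a density point of $Z$, a point of $L^1$-differentiability of $u$, and a Lebesgue point of $Du$ (in $L^p$) and of $J_u$. In the Jacobian case it is also a Lebesgue point of $h(J_u)$. In the inverse case, (Q3) lets us assume that $u(x)$ is a density point of $Z'=u(Z)$ and an $L^q$ Lebesgue point of $Du^{-1}$, with value $Du(x)^{-1}$.

For such $x$, put $L(x)=C(1+|Du(x)|+|Du(x)^{-1}|)$. We claim that for every $R$ and all sufficiently small $\tau$,
$$|g-A_x|\le L(x)\delta,\qquad|Dg|+|(Dg)^{-1}|\le L(x)\qquad\text{on }B(x,3R\delta).\tag{7.1}$$

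The homeomorphisms $z\mapsto(f(x+\delta z)-u(x))/\delta$ converge in $W^{1,1}_{\rm loc}$ to $z\mapsto Du(x)z$. By (2.1), their oscillation on a ball of radius $r$ is at most $4\pi r|Du(x)|+o(1)$. So they converge locally uniformly. Since $|g-f|\le\delta$, this proves the first bound. By the definition of $\rho$, it also gives
$$\frac{\rho(x+\delta z)}\delta\longrightarrow\frac{\varepsilon_0\,\sigma_0(u(x))}{2|Du(x)|}\quad\text{locally uniformly in }z.$$
Hence $|Dg|\lesssim|Du(x)|$ on the ball, by (3.2).

Moreover, the triangles meeting the ball have diameter comparable to $\delta$, with constants depending on $x$. In the Jacobian case, (5.2) therefore gives $J_g\gtrsim\operatorname{avg}_TJ_u\ge J_u(x)/2$ for small $\tau$. This bounds $|(Dg)^{-1}|=|Dg|/J_g$. In the inverse case, the bound follows from Proposition 4.2 and the Lebesgue property of $u(x)$. This proves (7.1).

**Step 3: surgery.** Fix $\varepsilon>0$. By Egorov's theorem, choose a compact $Z_\varepsilon\subset Z$ with $|Z\setminus Z_\varepsilon|<\varepsilon$, on which $L(x)\le L$ and all the limits in Step 2 are uniform for each integer $R$. Take $R$ large in terms of $L$ and $\varepsilon$, and then $\tau$ small.

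By Fubini's theorem, some translate of $2R\delta\,\mathbb Z^2$ has at least $|Z_\varepsilon|/(2R\delta)^2$ points $x$ in $Z_\varepsilon$. The squares $Q_x=x+[-R\delta,R\delta]^2$ have disjoint interiors. Their union $U$ satisfies $|U|\ge|Z|-\varepsilon$, and $|U\setminus Z|\le\varepsilon$ by density. So $|Z\setminus U|\le2\varepsilon$.

Apply the square version of Lemma 6.1 to $A_x^{-1}\circ g$, rescaled about $x$ by $1/\delta$. This changes $g$ inside each $Q_x$ and keeps its values on $\partial Q_x$. We obtain a locally bi-Lipschitz homeomorphism $\tilde g:\Omega\to\Omega'$. It equals $A_x$ on $Q_x$ outside a frame of relative area at most $C(L)/R$. On that frame, $|D\tilde g|+|(D\tilde g)^{-1}|\le C(L)$.

By the Lebesgue properties,
$$\int_U|D\tilde g-Du|^p\le\frac{C(L)}R+o(1)\le\varepsilon .$$
In the Jacobian case, the same bound holds for $\int_U|h(J_{\tilde g})-h(J_u)|$. On $Z\setminus U$ we have $\tilde g=g$, and Step 1 applies. Letting $\varepsilon\to0$ and $\tau=\tau(\varepsilon)\to0$, we get
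$$D\tilde g\to Du\ \text{ in }L^p(Z),\quad\text{and in the Jacobian case}\quad h(J_{\tilde g})\to h(J_u)\ \text{ in }L^1(Z).\tag{7.2}$$
In setting (I) we can also require $\|\tilde g-u\|_\infty\le\varepsilon$, and $|\tilde g-u|\le\delta d$ outside $U$.

For Theorem A, $Z$ has full measure. So (7.2) and Lemma 6.2 give the required maps $u_k$. Each $u_k-u$ tends to zero at $\partial\Omega$, so it lies in $W_0^{1,p}$. This proves Theorem A.

**Step 4: the inverse case.** By (Q3), $Du=0$ a.e. on $\Omega\setminus Z$. There $Dg_\tau\to0$ a.e., by (3.1), (3.2) and Lebesgue's theorem. With equi-integrability and the estimate on $U$, this gives $D\tilde g\to Du$ in $L^p(\Omega)$.

The set $Z'$ is exactly the set where $u^{-1}$ is differentiable with positive Jacobian. So $Du^{-1}=0$ a.e. on $\Omega'\setminus Z'$. Proposition 4.2 and equi-integrability give $Dg_\tau^{-1}\to0$ in $L^q(\Omega'\setminus Z')$.

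Let $U'=g(U)=\tilde g(U)$. Each $\tilde g(Q_x)$ lies in $B(u(x),C(L)R\delta)$. On it, $D\tilde g^{-1}=Du(x)^{-1}$ outside the image of the frame. The Lebesgue and density properties of $u(x)$ give
$$\int_{U'}|D\tilde g^{-1}-Du^{-1}|^q\le\frac{C(L)}R+o(1)\le\varepsilon,\qquad|U'\setminus Z'|\le\varepsilon .$$
Also $|\tilde g(Q_x)|\ge(1-C(L)/R)J_u(x)|Q_x|$, so $|U'|\ge\int_UJ_u-\varepsilon$. Since $|Z'|=\int_ZJ_u$,
$$|Z'\setminus U'|\le\int_{Z\setminus U}J_u+2\varepsilon\longrightarrow0 .$$
Outside $U'$ we have $\tilde g^{-1}=g^{-1}$. So equi-integrability yields $D\tilde g^{-1}\to Du^{-1}$ in $L^q(\Omega')$. Uniform convergence of $\tilde g$ implies that $\tilde g^{-1}\to u^{-1}$ pointwise, hence in $L^q$. Lemma 6.2 completes the proof of Theorem B. ∎

## 8. Proof of Theorem C

The conditions in part 2 are necessary, as explained in Section 1. By (Q2), it suffices to find bi-Lipschitz homeomorphisms with boundary values $u_0$ that satisfy (1.1).

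**Reduction to the disc.** We check that the hypotheses and this conclusion are invariant under composition with fixed bi-Lipschitz homeomorphisms of the plane. For composition on the right, this follows from change of variables, admissibility of $h$, and Vitali's theorem.

For composition on the left with $\Phi$, let $v_k$ be homeomorphisms onto $\Omega'$ with $v_k\to v$ in $W^{1,p}$ and $J_v>0$ a.e. For open $N$ we have $\int_{v_k^{-1}(N)}J_{v_k}\le|N\cap\Omega'|$. By Fatou's lemma the same holds for $v$. Hence the preimages of a small open set have small measure, uniformly for large $k$.

Lusin's theorem now gives $D\Phi\circ v_k\to D\Phi\circ v$ in measure. The chain rule holds a.e. where the Jacobian is positive, and $|D(\Phi\circ v_k)|\le C|Dv_k|$ a.e. By Vitali's theorem and admissibility, each convergence in (1.1) is preserved. Finally, $\int J_v=|\Omega'|$ holds exactly when $v$ pushes $J_v\,dx$ forward to Lebesgue measure on $\Omega'$. This is also invariant.

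We may thus assume that $\Omega=\mathbb D$ and $u_0=\mathrm{id}$. Extend $u$ by the identity.

**For $p\ge2$, the conditions in part 2 hold.** The Jacobian is a null Lagrangian, so $\int_{\mathbb D}J_u=\pi$. A $W^{1,2}_{\rm loc}$ map with $J_u>0$ a.e. is continuous [13, Chapter 2].

Let $V$ be bounded and open, with $y\notin u(\partial V)$. Then
$$\deg(u,V,y)=\int_V\phi(u)J_u$$
for a bump function $\phi\ge0$ of integral one, concentrated near $y$ and positive at $y$. So this degree is at least one if $y\in u(V)$. The total degree is one. Hence every fibre of $u$ is nonempty and connected.

For $|y|>1$, the point $y$ is isolated in its fibre, so it is the whole fibre. Thus $u$ maps $\overline{\mathbb D}$ onto itself with connected fibres, and (Q5) applies.

**Boundary values.** For every $p>1$ we are now in setting (II). The maps $\tilde g$ satisfy (7.2) on $\mathbb D$ and equal $g_\tau$ outside $\mathbb D$.

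Fix $0<\kappa<\frac14$. Outside $\mathbb D$ we have $f=\mathrm{id}$ and $\omega\ge1$. So the proof of (7.1) gives, for small $\tau$ and an absolute $L$,
$$|g(z)-z|\le L\delta,\qquad|Dg|+|(Dg)^{-1}|\le L\qquad\text{for }1+\kappa\le|z|\le2 .$$
Apply Lemma 6.1, rescaled by $\delta$, on the circle $|z|=1+2\kappa$. It extends the restriction of $\tilde g$ to $\overline B(0,1+2\kappa)$ to a bi-Lipschitz homeomorphism $\hat g$ of $\mathbb R^2$. Outside that disc, $D\hat g$ and $(D\hat g)^{-1}$ are bounded by an absolute constant. For small $\tau$, $\hat g$ is the identity on $|z|\ge1+3\kappa$.

By these bounds and Step 1, the integral of $|D\hat g|^p+h(J_{\hat g})$ over $1<|z|<1+3\kappa$ tends to zero with $\kappa$. Put
$$v(z)=\frac{\hat g((1+3\kappa)z)}{1+3\kappa}.$$
This is a bi-Lipschitz homeomorphism of $\overline{\mathbb D}$, equal to the identity on $\partial\mathbb D$. Let $\kappa,\varepsilon\to0$, with $\tau$ small enough in terms of both. By (7.2) and the continuity of dilations in $L^p$ and $L^1$, we get $Dv\to Du$ in $L^p(\mathbb D)$ and $h(J_v)\to h(J_u)$ in $L^1(\mathbb D)$. Poincaré's inequality gives (1.1). ∎
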